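\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\ep}{\varepsilon}
\title{Operator norm classification and stability for actions of
discrete amenable groups on factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
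We show that any two outer actions of a countable amenable group on the
AFD factor of type II$_1$ are approximately conjugate in the operator
norm. The same holds for centrally free actions on an injective factor
which have the same Connes-Takesaki module. These results follow from a
complete classification of approximate 1-cocycles in the operator norm:
they are trivial on infinite factors, and are classified by a Chern
character on factors of type II$_1$. We also give sharp homological
criteria for an approximate outer action to be close in norm to an action.
For $\bZ^d$ and a McDuff factor, this is always the case if and only if
$d\leq 3$ when the factor is finite, and $d\leq 2$ when it is infinite.
\end{abstract}

\section{Introduction}
By the work of Connes \cite{Co}, Jones \cite{J-act} and Ocneanu \cite{Oc},
a countable amenable group has only one outer action on the approximately
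finite dimensional (AFD) factor $R$ of type II$_1$, up to cocycle
conjugacy. Masuda \cite{Ma} adapted the intertwining argument of Evans and
Kishimoto \cite{EK} to this setting. He obtained one statement for all
McDuff factors: centrally free actions which agree modulo approximately
inner automorphisms are cocycle conjugate, through a cocycle as close to
$1$ as we like in the strong topology.

The strong topology is built into these proofs. They rest on two cohomology
vanishing theorems, which say that a 1-cocycle is almost a coboundary, and
that a small 2-cocycle is the coboundary of a small cochain. Both are
proved with Rohlin towers. The error is concentrated on the boundary of a
tower, so it has small trace but need not have small norm. For $\bZ$ one
can spread the error along the tower by a path of unitaries, as in
\cite{HO} and \cite{EK}. For larger groups such arguments meet higher
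homotopy obstructions, as the work of Izumi and Matui \cite{IM} on
$C^*$-algebras shows.

In this paper, we determine how much of the theory remains true in the
operator norm, for all countable amenable groups $G$. The uniqueness part
always remains true. Every 1-cocycle of an outer action on any factor is a
norm limit of coboundaries (Corollary \ref{cor:one}), and hence the cocycle
in Masuda's theorem can be taken close to $1$ in norm (Corollary
\ref{cor:class}). Thus two outer actions on $R$ can be conjugated so that,
on a given finite subset of $G$, they almost agree uniformly on the whole
unit ball.

The existence part depends on the homology of $G$. On McDuff factors of
type II$_1$, the 2-cohomology vanishing theorem with norm estimates holds
exactly when $H_{2k}(G,\bQ)=0$ for all $k\geq1$ (Corollary \ref{cor:two}).
Under a finiteness assumption on $G$, approximate outer actions on a McDuff
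factor are close in norm to actions exactly when $H_{2k}(G,\bQ)=0$ for all
$k\geq2$ in the finite case, and exactly when $H_3(G,\bQ)=0$ in the
infinite case (Theorem \ref{thm:stab}). For example, three almost commuting
automorphisms of $R$ which generate $\bZ^3$ in $\Out(R)$ are close to
commuting ones, while the same statement for four automorphisms is false.
All these results come from Theorem \ref{thm:main}, which computes the
nonabelian first cohomology of $G$ in a norm ultraproduct of factors.

In the finite case we follow the trace-kernel method of Schafhauser
\cite{Sc}. The closest results known to us are those of Hua and White
\cite{HW}, who use it to prove uniqueness in norm for embeddings of nuclear
$C^*$-algebras into II$_1$ factors, and of Gardella \cite{Ga}, who uses an
equivariant version to classify actions on nuclear $\mathcal Z$-stable
$C^*$-algebras. Lemma \ref{lem:uniq} is modelled on the stable uniqueness
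theorems of Dadarlat-Eilers \cite{DE} and Gabe-Szab\'o \cite{GS}. Even
cohomology is known to obstruct the stability of matrix representations by
Voiculescu \cite{Vo} and Dadarlat \cite{Da}. Our invariant is of the same
kind. What we prove is that, for outer actions, it is complete and takes
every possible value.

\section{Preliminaries and notations}
Throughout, $G$ is a countable discrete amenable group. Factors other than
ultraproducts have separable preduals, and $\tau$ denotes normalized
traces. We write $K\subset\subset G$ for a finite subset, and put
$d(g,K):=(|gK\setminus K|/|K|)^{1/2}$. By amenability, $d(g,K)$ can be made
arbitrarily small for finitely many $g$ at once.

For an action $\alpha$ and unitaries $v_g$, we put
$\partial v(g,h):=v_g\alpha_g(v_h)v_{gh}^*$. We call $v$ a cocycle if
$\partial v=1$. For a unitary $w$, the cocycles $v_g$ and
$wv_g\alpha_g(w^*)$ are called cohomologous. A cocycle action $(\beta,u)$
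satisfies
$$\beta_g\beta_h=\Ad u(g,h)\circ\beta_{gh},\qquad
u(g,h)u(gh,k)=\beta_g(u(h,k))u(g,hk).$$
It is outer if $\beta_g$ is outer for $g\neq e$. Unitaries $c_g$ untwist it
if $c_g\beta_g(c_h)u(g,h)=c_{gh}$. Note that $c$ untwists
$(\Ad v\circ\alpha,\partial v)$ if and only if $c_gv_g$ is an
$\alpha$-cocycle.

We use the following known results.

\begin{thm}\label{thm:known}
Let $M$ be a factor.\\
$(1)$ {\rm\cite[Theorem 3]{Ma}} Let $M$ be McDuff, and $\alpha,\beta$
centrally free actions of $G$ with
$\alpha_g\beta_g^{-1}\in\overline{\Int}(M)$ for all $g$. Then
$\Ad v_g\circ\alpha_g=\theta\beta_g\theta^{-1}$ for some $\alpha$-cocycle
$v$ and $\theta\in\overline{\Int}(M)$.\\
$(2)$ {\rm\cite[Theorem 4.1]{PSV}} If $M$ is of type II$_1$, every cocycle
of an outer action of $G$ is a pointwise $\|\cdot\|_2$-limit of
coboundaries.\\
$(3)$ {\rm\cite[Theorem 0.1]{Po}, \cite{Su}} Every outer cocycle action of
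$G$ on $M$ can be untwisted. Thus it has the form
$(\Ad v\circ\alpha,\partial v)$ for an outer action $\alpha$.\\
$(4)$ {\rm\cite{KR}} If $\theta\in\Aut(M)$ and $\|\theta-\id\|<2$, then
$\theta=\Ad u$ for a unitary $u$ with $\|u-1\|\leq\|\theta-\id\|$.\\
$(5)$ {\rm\cite[Theorem 1.2.1]{Co}} If $\theta$ is outer and $\ep>0$, every
nonzero projection majorizes a nonzero projection $f$ with
$\|f\theta(f)\|\leq\ep$.
\end{thm}

\begin{lem}\label{lem:wander}
Let $\{\theta_k\}_{k\in K}$ be finitely many automorphisms of a factor $M$
which are distinct modulo $\Int(M)$. For a projection $q$ and $\ep>0$,
there is a projection $f$ such that $q\theta_k(f)=0$ for all $k$,
$\|\theta_k(f)\theta_l(f)\|\leq\ep$ for $k\neq l$, and
$$\bigvee_k\theta_k^{-1}(q)\vee\bigvee_{k,l}\theta_k^{-1}\theta_l(f)=1.$$
In particular $|K|\tau(q)+|K|^2\tau(f)\geq1$ if $M$ is finite, and $f\sim1$
if $M$ is infinite and $q=0$.
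\end{lem}
\textbf{Proof.} Take a maximal family of nonzero projections $f_i$, each
having the first two properties, such that $\theta_k(f_i)\theta_l(f_j)=0$
for $i\neq j$ and all $k,l$. Then $f:=\sum f_i$ has the first two
properties. If the join were not $1$, successive applications of Theorem
\ref{thm:known}(5) to $\theta_k^{-1}\theta_l$, $k\ne l$, would give a new
member under its complement. The last claim holds since a finite join of
finite projections is finite. \hfill$\Box$

\medskip
Let $\omega$ be a free ultrafilter on $\mathbf N$. For factors $M_n$, we
denote by $\cM=\prod_\omega M_n$ their \emph{norm} ultraproduct, that is,
the $C^*$-algebra of bounded sequences modulo those with
$\lim_\omega\|x_n\|=0$. Unitaries and projections of $\cM$ lift to
sequences of the same kind. Actions $\alpha^n$ on $M_n$ give an action
$\alpha$ on $\cM$. We write $H^1(G,\cM)$ for the set of cohomology classes
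of $\alpha$-cocycles in $\cM$. Such a cocycle is represented by unitaries
$v^n_g$ with $\lim_\omega\|\partial v^n(g,h)-1\|=0$.

Consider countably many $*$-polynomial equations with coefficients in
$\cM$, in bounded unknowns and their images under automorphisms which act
termwise. If every finite subsystem has arbitrarily good approximate
solutions, then the whole system has an exact solution
\cite[Lemma A.1]{Ki}. We call this \emph{the diagonal argument}.

Suppose that all $M_n$ are of type II$_1$. Let $J\subset\cM$ be the ideal
of sequences with $\lim_\omega\|x_n\|_2=0$, so that $\cM/J$ is the tracial
ultraproduct. Let $\bR^\omega$ be the space of real sequences modulo
equality for $\omega$-almost all $n$, and put
$$I:=\{(t_n)\in\bR^\omega\mid \lim\nolimits_\omega t_n=0\}.$$
This is a nonzero vector space. The map $\Tr\colon(p_n)\mapsto(\tau(p_n))$
identifies $K_0(\cM)$ with the bounded part of $\bR^\omega$. Since
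$K_0(\cM/J)=\bR$ and $K_1(\cM)=K_1(\cM/J)=0$, the six-term sequence gives
\begin{equation}\label{eq:KJ}
K_0(J)=I,\qquad K_1(J)=0.
\end{equation}

We now define the invariant. The homological Chern character and the
assembly map give
$$\mu\colon\bigoplus_{k\geq0}H_{2k}(G,\bQ)\cong K_0(BG)\otimes\bQ
\longrightarrow K_0(C^*(G))\otimes\bQ .$$
A cocycle $v$ in $\cM$ defines a $*$-homomorphism
$\rho_v\colon C^*(G)\to\prod_\omega(M_n\rtimes G)$ by
$\lambda_g\mapsto v_g\lambda_g$. We put
$$\ch(v):=\Tr\circ(\rho_{v*}-\rho_{1*})\circ\mu .$$
It depends only on the cohomology class of $v$. The limit trace pulls back
under $\rho_v$ to the canonical trace of $C^*(G)$, so $\ch(v)$ takes values
in $I$. It vanishes on $H_0(G,\bQ)$, whose image under $\mu$ is $\bQ[1]$.
We write $\ch_k(v)$ for its restriction to $H_{2k}(G,\bQ)$. If each $v^n$
is itself a cocycle, then $\rho_v$ is given by trace preserving
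$*$-homomorphisms $C^*(G)\to M_n\rtimes G$. Therefore
\begin{equation}\label{eq:flat}
\ch(v)=0\quad\mbox{if $v$ is represented by $\alpha^n$-cocycles.}
\end{equation}

Finally we recall some $KK$-theory. For a separable $G$-$C^*$-algebra $B$,
a cycle for $KK^G(\bC,B)$ is a triple $(E^+,E^-,T)$. Here $E^\pm$ are
countably generated Hilbert $G$-$B$-modules, and $T\in\cL(E^+,E^-)$ is
unitary and $G$-invariant modulo compact operators. It is degenerate if $T$
is an equivariant unitary.

\begin{thm}\label{thm:KK}
$(1)$ {\rm(\cite[Remarques 5.11]{BS}, see also \cite[Section 2]{GS})} A
cycle has class zero if and only if, after adding a degenerate cycle, it is
connected to a degenerate cycle by a norm continuous path of operators
$T$.\\
$(2)$ {\rm\cite{HK}, \cite[Theorem 8.5]{MN}} $G$ satisfies the Baum-Connes
conjecture with coefficients. Moreover, an object of $KK^G$ is zero if it
is zero in $KK^H$ for all finite subgroups $H$.\\
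$(3)$ {\rm\cite{Sc}} There is a unitary representation $\pi$ of $G$ in the
universal UHF algebra $\mathcal Q$ with $\tau(\pi(g))=0$ for $g\neq e$.
\end{thm}

\section{Classification}
The following is our main theorem.

\begin{thm}\label{thm:main}
Let $G$ be a countable discrete amenable group, $\alpha^n$ an outer action
of $G$ on a factor $M_n$ for each $n$, and $\cM=\prod_\omega M_n$.\\
$(1)$ If all $M_n$ are infinite, then $H^1(G,\cM)$ is a single point.\\
$(2)$ If all $M_n$ are of type II$_1$, then
$$\ch\colon H^1(G,\cM)\longrightarrow
\prod_{k\geq1}\Hom(H_{2k}(G,\bQ),I)=\prod_{k\geq1}H^{2k}(G,I)$$
is a bijection.
\end{thm}

The infinite case is elementary. It combines F\o lner averaging with
Pe\l czy\'nski's decomposition method.

\medskip\noindent
\textbf{Proof of Theorem \ref{thm:main}(1).}
For cocycles $u,v$, put $\gamma_g(x):=v_g\alpha_g(x)u_g^*$, and let $(u,v)$
be the space of $\gamma$-fixed elements of $\cM$. We first show that
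$(u,v)$ contains an isometry. Let $K\subset\subset G$. Apply Lemma
\ref{lem:wander} to $\{\Ad v^n_k\circ\alpha^n_k\}_{k\in K}$ with $q=0$ and
$\ep=1/n$. We get an isometry $r\in\cM$ such that the isometries
$\gamma_k(r)$, $k\in K$, have orthogonal ranges. The same is then true for
$k\in gK$. Hence $s:=|K|^{-1/2}\sum_{k\in K}\gamma_k(r)$ is an isometry
with $\|\gamma_g(s)-s\|\leq2d(g,K)$, and the diagonal argument proves the
claim.

Choose isometries $t^n_i\in M_n$ with $\sum_{i\geq1}t^n_it^{n*}_i=1$, and
define elements of $\cM$ by
$$u^\infty_g:=\Bigl(\sum_it^n_iu^n_g\alpha^n_g(t^{n*}_i)\Bigr)_n,\qquad
t:=(t^n_1)_n,\qquad \sigma:=\Bigl(\sum_it^n_{i+1}t^{n*}_i\Bigr)_n .$$
Infinite repetition does not change $\|\partial u^n(g,h)-1\|$, so
$u^\infty$ is a cocycle. The isometries $t\in(u,u^\infty)$ and
$\sigma\in(u^\infty,u^\infty)$ satisfy $tt^*+\sigma\sigma^*=1$. Take an
isometry $s\in(u^\infty,v)$. Then $a:=st\in(u,v)$ and
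$b:=1-ss^*+s\sigma s^*\in(v,v)$ are isometries with $aa^*+bb^*=1$. By
symmetry there are isometries $a'\in(v,u)$ and $b'\in(u,u)$ with
$a'a'^*+b'b'^*=1$. Then $ab'^*+ba'^*$ is a unitary in $(u,v)$.
\hfill$\Box$

\medskip
Until the end of the proof of (2), all $M_n$ are of type II$_1$. We first
move the problem into $J$.

\begin{lem}\label{lem:intoJ}
Every cocycle $v$ in $\cM$ is cohomologous to one with values in $1+J$.
\end{lem}
\textbf{Proof.} Let $x\in M_n$ and $g\in G$. The element $z$ of least
2-norm in the weakly closed convex hull of
$\{\alpha^n_g(y)xy^*\mid y\in U(M_n)\}$ satisfies $\alpha^n_g(y)z=zy$ for
all $y$. Hence $z=\delta_{g,e}\tau(x)$, and some unitary $y$ satisfies
$$\|\alpha^n_g(y)x-xy\|_2\geq\tfrac12\|x-\delta_{g,e}\tau(x)\|_2 .$$
This statement passes to $\cM/J$. Adjoining such unitaries countably many
times, we find an invariant II$_1$ subfactor of $\cM/J$ with separable
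predual, which contains the images of all $v_g$, and on which the action is
outer. By Theorem \ref{thm:known}(2) and the diagonal argument for the
2-norm, the image of $v$ is the coboundary of a unitary of $\cM/J$. It
remains to lift this unitary. \hfill$\Box$

\medskip
The next lemma says that every Hilbert $G$-module fits into $J$. It will
remove the stabilization inherent in $KK$-theory. From now on $B$ denotes a
separable $\alpha$-invariant $C^*$-subalgebra of $J$.

\begin{lem}\label{lem:embed}
Let $E$ be a countably generated Hilbert $G$-$B$-module. Then there is an
equivariant $*$-homomorphism $\psi\colon\cK(B\oplus E)\to J$ whose
restriction to the corner $B=\cK(B)$ is the inclusion.
\end{lem}
\textbf{Proof.} Let $(a_n)$, $a_n\geq0$, represent a strictly positive
element of $B$. Let $q_n$ be the spectral projection of $a_n$ for
$(\|a_n\|_2^{1/2},\infty)$. Then $\tau(q_n)\leq\|a_n\|_2$, so $q:=(q_n)$
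lies in $J$, and $qb=b=bq$ for $b\in B$. By Kasparov's stabilization
theorem, there is a (non-equivariant) map $E\to\ell^2(B)$,
$\xi\mapsto(c_i(\xi))_i$, which preserves inner products.

Fix $K\subset\subset G$ and $m\in\mathbf N$. Lemma \ref{lem:wander} gives a
projection $f=(f_n)\in\cM$ with $\lim_\omega\tau(f_n)\geq|K|^{-2}$ such
that $q$ and $\alpha_k(f)$, $k\in K$, are mutually orthogonal. Since
$q\in J$, there are $r_1,\dots,r_m\in f\cM$ with $r_i^*r_j=\delta_{i,j}q$.
Put
$$\iota_K(\xi):=|K|^{-1/2}\sum_{k\in K}\sum_{i\leq m}
\alpha_k\bigl(r_ic_i(k^{-1}\xi)\bigr).$$
Then $q\iota_K(\xi)=0$, and
$$\iota_K(\xi)^*\iota_K(\eta)=|K|^{-1}\sum_{k\in K}
\alpha_k\Bigl(\sum_{i\leq m}c_i(k^{-1}\xi)^*c_i(k^{-1}\eta)\Bigr).$$
Thus $\|\iota_K(\xi)\|\leq\|\xi\|$, and the right side tends to
$\langle\xi,\eta\rangle$ as $m\to\infty$. With the same $r_i$ we have
$\alpha_g(\iota_K(\xi))=\iota_{gK}(g\xi)$, and so
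$$\|\alpha_g(\iota_K(\xi))-\iota_K(g\xi)\|\leq2d(g,K)\|\xi\|.$$
Apply the diagonal argument on a countable dense invariant subset of $E$,
and extend by continuity. We get an equivariant map $\iota\colon E\to\cM$
with $q\iota(\xi)=0$ and $\iota(\xi)^*\iota(\eta)=\langle\xi,\eta\rangle$.
The last identity forces $\iota$ to be $B$-linear with range in $J$. The
map $\tilde\iota(b\oplus\xi):=b+\iota(\xi)$ is also equivariant and
preserves inner products. Hence
$\zeta\langle\zeta',\cdot\,\rangle\mapsto
\tilde\iota(\zeta)\tilde\iota(\zeta')^*$ extends to the desired $\psi$.
\hfill$\Box$

\medskip
For a separable $G$-$C^*$-algebra $A$, put
$KK^G(A,J):=\varinjlim_BKK^G(A,B)$. Forgetting the action gives
$\ind\colon KK^G(\bC,J)\to K_0(J)=I$. For a cocycle $u$ with values in
$1+B$, let $B_u$ be the module $B$ with the action
$b\mapsto u_g\alpha_g(b)$. Two cocycles $u,v$ with values in $1+J$ define a
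class
$$[u,v]:=[(B_u,B_v,1)]\in KK^G(\bC,J),$$
where $B$ contains all $u_g-1$ and $v_g-1$. This is the class of a Cuntz
pair. In particular, the construction commutes with equivariant
$*$-homomorphisms of the coefficient algebra.

\begin{lem}\label{lem:uniq}
If $[u,v]=0$, then $u$ and $v$ are cohomologous.
\end{lem}
\textbf{Proof.} Choose $B$ so large that the class vanishes in
$KK^G(\bC,B)$. By Theorem \ref{thm:KK}(1), there are a module $E$ and a
norm continuous path of cycles $(B_u\oplus E,B_v\oplus E,T_t)$ such that
$T_0=1$ and $T_1$ is an equivariant unitary. Write $\cL=\cL(B\oplus E)$ and
$\cK=\cK(B\oplus E)$, and let $\sigma$ be the action of $G$ on $\cL$. Put
$\tilde u_g:=u_g\oplus1$ and $\tilde v_g:=v_g\oplus1$. Then
$\tilde v_g\sigma_g(T_1)=T_1\tilde u_g$.

The image of $T_t$ is a path of unitaries in $(\cL/\cK)^G$. So there are
self-adjoint $h_1,\dots,h_m\in\cL$, invariant modulo $\cK$, such that
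$Z:=e^{ih_1}\cdots e^{ih_m}$ equals $T_1$ modulo $\cK$. We may replace each
$h_j$ by $|K|^{-1}\sum_{k\in K}\tilde u_k\sigma_k(h_j)\tilde u_k^*$, which
is the same modulo $\cK$. Hence, for given $F\subset\subset G$ and $\ep>0$,
we may assume $\|\tilde u_g\sigma_g(Z^*)-Z^*\tilde u_g\|<\ep$ for $g\in F$.
The unitary $W:=T_1Z^*$ lies in $1+\cK$, and
$$\|\tilde v_g\sigma_g(W)-W\tilde u_g\|<\ep,\qquad g\in F.$$
Extend the map $\psi$ of Lemma \ref{lem:embed} unitally. Since
$\psi(\tilde u_g)=u_g$ and $\psi(\tilde v_g)=v_g$, the unitary $w:=\psi(W)$
satisfies $\|v_g\alpha_g(w)-wu_g\|<\ep$ for $g\in F$. Now apply the
diagonal argument. \hfill$\Box$

\begin{lem}\label{lem:exist}
If $x\in KK^G(\bC,J)$ and $\ind(x)=0$, then $x=[v,1]$ for a cocycle $v$
with values in $1+J$.
\end{lem}
\textbf{Proof.} Represent $x$ by a cycle $(E^+,E^-,T)$ over $B$, with $B$
so large that the index vanishes in $K_0(B)$. After adding the degenerate
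cycle $(\ell^2(B),\ell^2(B),1)$, we may regard $T$ as a unitary of the
corona algebra of $B\otimes\cK(\ell^2)$ with trivial $K_1$-class. After
adding further copies, it lifts to a unitary. Thus we may assume that $T$
is unitary. Identifying $E^+$ with $E:=E^-$ by $T$, we get $x=[(E_c,E,1)]$,
where the action on $E_c$ is that of $E$ twisted by a cocycle
$c_g\in1+\cK(E)$.

Put $\cK:=\cK(B\oplus E)$ and $\tilde c_g:=1\oplus c_g$. Let
$y:=[(\cK_{\tilde c},\cK,1)]\in KK^G(\bC,\cK)$. The Morita equivalence
$B\oplus E$ takes $y$ to $x$, and its inverse is the corner embedding
$j\colon B\to\cK$. So $y=j_*(x)$. For $\psi$ as in Lemma \ref{lem:embed},
$\psi\circ j$ is the inclusion $B\subset J$. Therefore
$x=\psi_*(y)=[\psi(\tilde c),1]$ in $KK^G(\bC,J)$. \hfill$\Box$

\medskip
It remains to compute $KK^G(\bC,J)$. Let
$D:=\bigotimes_{i=1}^\infty\mathcal Q$ with the action
$\bigotimes_i\Ad\pi(g)$, where $\pi$ is as in Theorem \ref{thm:KK}(3). This
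algebra removes the contribution of the torsion elements of $G$, in the
spirit of \cite{AAS}.

\begin{lem}\label{lem:D}
For a finite subgroup $H$, we have $K_0(D\rtimes H)=\bQ[1]\cong\bQ$ and
$K_1(D\rtimes H)=0$. The map $\mu$ and the inclusion
$C^*(G)\subset D\rtimes G$ induce an isomorphism
$\bigoplus_{k\geq0}H_{2k}(G,\bQ)\cong K_0(D\rtimes G)$.
\end{lem}
\textbf{Proof.} The algebra $D\rtimes H$ is the inductive limit of the AF
algebras $\mathcal Q^{\otimes m}\rtimes H\cong
\mathcal Q^{\otimes m}\otimes C^*(H)$. The $K_0$-group of each of them is
the rational representation ring of $H$. The connecting maps multiply
characters by $\tau\circ\pi=\delta_e$. Hence the limit is the line spanned
by the regular representation, which is the class $[1]$.

Let $K^G_*(X;D)$ be equivariant $K$-homology with $G$-compact supports. It
is a homology theory on proper $G$-CW complexes, with
$K^G_*(G/H;D)=K_*(D\rtimes H)$. In particular its values are rational
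vector spaces. The map in question is the composition
$$K^G_0(EG;\bC)\otimes\bQ\to K^G_0(EG;D)\to K^G_0(\underline EG;D)\to
K_0(D\rtimes G).$$
The first arrow is an isomorphism, since the cells of $EG$ are free and
$K_*(\bC)\otimes\bQ=K_*(D)$. The last one is an isomorphism by Theorem
\ref{thm:KK}(2). Next, the group
$$K^G_*(EG\times G/H;D)\cong K_*(BH)\otimes\bQ\cong\bQ$$
is spanned by the class of a point, which maps to $[1]\in K_0(D\rtimes H)$.
So the projection $EG\times X\to X$ induces an isomorphism for $X=G/H$, and
hence for every proper $X$. Taking $X=\underline EG$, we see that the
middle arrow is an isomorphism. \hfill$\Box$

\medskip
Let $\bar D$ be the weak closure of $D$ in its tracial representation, and
put $\mathcal P:=\prod_\omega\bigl((M_n\bar\otimes\bar D)\rtimes G\bigr)$.
The natural $*$-homomorphism $(B\otimes D)\rtimes G\to\mathcal P$ has range
in the ideal of 2-null sequences. So it induces
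$\Tr\colon K_0((B\otimes D)\rtimes G)\to I$. For $x\in KK^G(A,B)$, we
compose this with the map on $K_0$ given by the descent of $x\otimes1_D$.
We obtain a natural transformation
$$\Theta_A\colon KK^G(A,J)\to\Hom\bigl(K_0((A\otimes D)\rtimes G),I\bigr).$$
For a projection $p\in A$, the naturality of descent gives
\begin{equation}\label{eq:unit}
\Theta_A(x)[p\otimes1]=x_*[p]\in K_0(J)=I .
\end{equation}

\begin{lem}\label{lem:theta}
$\Theta_\bC$ is an isomorphism.
\end{lem}
\textbf{Proof.} Both sides of $\Theta_A$ are cohomological functors on the
triangulated category $KK^G$, because $I$ is divisible. Both turn countable
direct sums into products. For the left side this uses that countably many
$B$ are contained in a single one. Hence the objects $A$ such that $\Theta$
is bijective for $A$ and its suspension form a localizing subcategory.

We show that it contains $A=c_0(G/H)$ for a finite subgroup $H$. We have
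$KK^G_*(A,J)=KK^H_*(\bC,J)=K_*(J\rtimes H)$. The algebra $J\rtimes H$ is
the ideal of 2-null sequences for the II$_1$ factors $M_n\rtimes H$. By
(\ref{eq:KJ}), $K_1(J\rtimes H)=0$, and the induction map
$K_0(J)\to K_0(J\rtimes H)$ is bijective. Induction followed by restriction
is $\sum_{h\in H}\alpha_{h*}=|H|$, so the restriction
$KK^H(\bC,J)\to K_0(J)$ is bijective too. On the other side,
$(A\otimes D)\rtimes G$ has $D\rtimes H$ as a full corner. By Lemma
\ref{lem:D}, its $K_1$-group is zero and its $K_0$-group is
$\bQ[\delta_H\otimes1]$. By (\ref{eq:unit}), $\Theta_A$ is exactly the
restriction map. This proves the claim.

It is known that $\bC$ lies in the localizing subcategory $\mathcal T$
generated by these $c_0(G/H)$ \cite{MN}. We recall the reason. Brown
representability gives an exact triangle $P\to\bC\to N$ with
$P\in\mathcal T$ and $KK^L_*(\bC,N)=0$ for all finite subgroups $L$. For
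finite $H$, the object $N$ of $KK^H$ lies in the localizing subcategory
generated by the algebras $C(H/L)$, and it is also right orthogonal to
them. So $N=0$ in $KK^H$, and $N=0$ in $KK^G$ by Theorem \ref{thm:KK}(2).
\hfill$\Box$

\medskip\noindent
\textbf{Proof of Theorem \ref{thm:main}(2).}
By Lemma \ref{lem:intoJ}, we need only consider cocycles $u,v$ with values
in $1+J$. Extend $\rho_v$ to $\Phi_v\colon D\rtimes G\to\mathcal P$ by
$d\mapsto1\otimes d$. The descent of $[u,v]\otimes1_D$ is the Cuntz pair
given by the formulas defining $\Phi_u$ and $\Phi_v$. Hence
$\Theta_\bC([u,v])=\Tr\circ(\Phi_{u*}-\Phi_{v*})$. By Lemmas \ref{lem:D}
and \ref{lem:theta}, we thus have an isomorphism
$$KK^G(\bC,J)\cong\prod_{k\geq0}\Hom(H_{2k}(G,\bQ),I)$$
which takes $[u,v]$ to $\ch(u)-\ch(v)$. By (\ref{eq:unit}), its component
for $k=0$ is $\ind$. So $\ch$ is injective by Lemma \ref{lem:uniq}, and
surjective by Lemma \ref{lem:exist}. \hfill$\Box$

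\medskip
We turn to applications.

\begin{cor}\label{cor:one}
Let $\alpha$ be an outer action of $G$ on a factor $M$, and $v$ an
$\alpha$-cocycle. For any $F\subset\subset G$ and $\ep>0$, there is
$w\in U(M)$ with $\|wv_g\alpha_g(w^*)-1\|<\ep$ for all $g\in F$.
\end{cor}
\textbf{Proof.} If $M$ is of type I, then $G$ is trivial. Otherwise the
constant sequence $v$ is a coboundary in $\prod_\omega M$ by Theorem
\ref{thm:main} and (\ref{eq:flat}). \hfill$\Box$

\medskip
Amenability is necessary here, already for the 2-norm on $R$
\cite[Theorem 4.1]{PSV}.

\begin{cor}\label{cor:class}
Let $M$ be a McDuff factor, and $\alpha,\beta$ centrally free actions of
$G$ with $\alpha_g\beta_g^{-1}\in\overline{\Int}(M)$ for all $g$. For any
$F\subset\subset G$ and $\ep>0$, there are $\theta\in\overline{\Int}(M)$
and an $\alpha$-cocycle $v$ such that
$$\Ad v_g\circ\alpha_g=\theta\beta_g\theta^{-1}\quad(g\in G),\qquad
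\|v_g-1\|<\ep\quad(g\in F).$$
In particular $\|\alpha_g-\theta\beta_g\theta^{-1}\|<2\ep$ for $g\in F$.
\end{cor}
\textbf{Proof.} Take $v,\theta$ from Theorem \ref{thm:known}(1), and $w$
from Corollary \ref{cor:one}. Replace them by $wv_g\alpha_g(w^*)$ and
$\Ad w\circ\theta$. \hfill$\Box$

\medskip
For an injective factor of type II or III, $\overline{\Int}(M)$ is the
kernel of the Connes-Takesaki module \cite{KST}. So Corollary
\ref{cor:class} applies to any two centrally free actions with the same
module, and in particular to any two outer actions on $R$.

\begin{cor}\label{cor:two}
Consider the following statement about $G$ and a factor $M$.
\begin{quote}
For any $F\subset\subset G$ and $\ep>0$, there are $F'\subset\subset G$ and
$\delta>0$ such that every outer cocycle action $(\beta,u)$ on $M$ with
$\|u(g,h)-1\|<\delta$, $g,h\in F'$, is untwisted by some $c$ with
$\|c_g-1\|<\ep$, $g\in F$.
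\end{quote}
It holds if $M$ is infinite. If $M$ is of type II$_1$, it holds when
$H_{2k}(G,\bQ)=0$ for all $k\geq1$, and this condition is necessary when
$M$ is McDuff.
\end{cor}
\textbf{Proof.} Suppose that $(\beta^n,u^n)$ are counterexamples for fixed
$F,\ep$, with $\|u^n(g,h)-1\|\to0$ for all $g,h$. Write them as
$(\Ad v^n\circ\alpha^n,\partial v^n)$ by Theorem \ref{thm:known}(3). Then
$v=(v^n)$ is a cocycle in $\cM$. Under either assumption, Theorem
\ref{thm:main} gives a unitary $w=(w_n)$ with $v_g=w\alpha_g(w^*)$. The
unitaries $c^n_g:=w_n\alpha^n_g(w_n^*)v^{n*}_g$ untwist $(\beta^n,u^n)$,
and $\lim_\omega\|c^n_g-1\|=0$. This is a contradiction.

A McDuff factor has an outer action $\alpha$ of $G$. Suppose that it is of
type II$_1$, and that $H_{2k}(G,\bQ)\neq0$ for some $k\geq1$. Take a
cocycle $v$ in $\prod_\omega M$ with $\ch(v)\neq0$. If the statement held,
there would be $c^n$ with $\lim_\omega\|c^n_g-1\|=0$ such that $c^n_gv^n_g$
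is an $\alpha$-cocycle. This contradicts (\ref{eq:flat}). \hfill$\Box$

\section{Stability}
Let $G=\langle S\mid\mathcal R\rangle$ be a finite presentation, and
$0<\delta\leq2$. By a $\delta$-action on a factor $M$ we mean automorphisms
$\beta_s$, $s\in S$, such that $\|\beta_r-\id\|<\delta$ for every relator
$r\in\mathcal R$, where $\beta_r$ is the corresponding product. By Theorem
\ref{thm:known}(4), it induces a homomorphism $G\to\Out(M)$. We call it
outer if this homomorphism is injective. We say that $G$ is \emph{norm
stable on $M$} if for every $\ep>0$ there is $\delta>0$ with the following
property: for every outer $\delta$-action $\beta$, there is an action
$\gamma$ of $G$ with $\|\beta_s-\gamma_s\|<\ep$, $s\in S$.

\begin{thm}\label{thm:stab}
Let $G$ be a finitely presented amenable group such that $H_3(G,\bZ)$ is
finitely generated, and $M$ a McDuff factor.\\
$(1)$ If $M$ is of type II$_1$, then $G$ is norm stable on $M$ if and only
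if $H_{2k}(G,\bQ)=0$ for all $k\geq2$.\\
$(2)$ If $M$ is infinite, then $G$ is norm stable on $M$ if and only if
$H_3(G,\bQ)=0$.\\
The ``if'' parts do not need the McDuff property.
\end{thm}

An automorphism does not see scalar multiples of the unitary implementing
it. The next lemma explains why this removes $H_2$ from the criterion. We
use that $\tau\circ\log$ is invariant under automorphisms, and that
$\tau(\log xy)=\tau(\log x)+\tau(\log y)$ for unitaries $x,y$ close to $1$
in norm.

\begin{lem}\label{lem:ch1}
Let all $M_n$ be of type II$_1$, and $v=(v^n)$ a cocycle in $\cM$. Then
$$\kappa(g,h):=\Bigl(\frac1{2\pi i}\tau(\log\partial v^n(g,h))\Bigr)_n$$
is an $I$-valued 2-cocycle, and $\ch_1(v)=0$ if and only if $\kappa$
vanishes on $H_2(G,\bZ)$.
\end{lem}
\textbf{Proof.} Put $\rho^n(g):=v^n_g\lambda_g\in M_n\rtimes G$, so that
$\rho^n(g)\rho^n(h)=\partial v^n(g,h)\rho^n(gh)$. Associativity and the
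above properties of $\tau\circ\log$ show that $\kappa$ is a cocycle. Every
$z\in H_2(G,\bZ)$ is the image of the fundamental class of a closed
oriented surface, given by a relation $\prod_j[a_j,b_j]=e$ in $G$. By the
same properties, $\langle\kappa,z\rangle$ is, up to sign,
$$\Bigl(\frac1{2\pi i}\tau\Bigl(\log\prod_j[\rho^n(a_j),\rho^n(b_j)]
\Bigr)\Bigr)_n .$$
The Exel-Loring formula for tracial $C^*$-algebras, due to Carri\'on and
Dadarlat \cite{CD}, states that for a sufficiently multiplicative map on a
surface group, this number is the trace of the push-forward of the
assembled fundamental class. Hence $\ch_1(v)(z)=\pm\langle\kappa,z\rangle$.
\hfill$\Box$

\medskip
In the infinite case we need 2-cohomology vanishing in $\cM$. The proof
uses a scaling element in the sense of Blackadar and Cuntz \cite{BC}.

\begin{lem}\label{lem:untwist}
Let all $M_n$ be infinite, and $(\beta,u)$ a cocycle action of $G$ on $\cM$
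such that each $\beta_g$ acts termwise. Then $(\beta,u)$ can be untwisted
in $\cM$.
\end{lem}
\textbf{Proof.} Extend $\beta_g$ to $A:=\cM\otimes\cK(\ell^2(G))$ by
tensoring with $\id$. The unitary multipliers
$c_g:=\sum_ku(g,k)^*\otimes e_{gk,k}$ untwist it. So
$\gamma_g:=\Ad c_g\circ\beta_g$ is an action, and it restricts to the left
translation on $c_0(G)\subset A$.

Fix $F\subset\subset G$ and $\ep>0$. Choose $K\subset\subset G$ with
$e\in K$ and $d(g,K)\leq\ep$ for $g\in F$. Choose a finitely supported
$a\colon G\to[0,1]$, equal to $1$ on $K$, with $|a(gk)-a(k)|\leq\ep^2$ for
$g\in F$, $k\in G$. Let $f\in\cM$ be a projection with $f\sim1-f\sim1$.
Take $r\in A$ such that $rr^*=f\otimes e_{e,e}$ and $r^*r$ is the
characteristic function of $K^{-1}\mathrm{supp}(a)$. Put
$$x:=|K|^{-1/2}\sum_{k\in K}\gamma_k(r)a^{1/2},\qquad V:=x+(1-a)^{1/2}.$$
Then $x^*x=a$ and $ax=x$, so $V$ is an isometry. We have
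$\|\gamma_g(V)-V\|\leq4\ep$ for $g\in F$. The projection $p:=1-VV^*$ lies
in a matrix algebra over $\cM$, and majorizes $(1-f)\otimes e_{e,e}$. Hence
it is represented by infinite projections, and there is $y\in A$ with
$y^*y=1\otimes e_{e,e}$ and $yy^*=p$.

Define $v_g\in\cM$ by $v_g\otimes e_{e,e}:=y^*c_g\beta_g(y)$. For $g\in F$
we have $\|\gamma_g(p)-p\|\leq8\ep$. It follows that $v_gv_g^*-1$,
$v_g^*v_g-1$ and $v_g\beta_g(v_h)u(g,h)-v_{gh}$ have norm at most $8\ep$.
Now apply the diagonal argument. \hfill$\Box$

\medskip\noindent
\textbf{Proof of Theorem \ref{thm:stab}.}
We first prove both ``if'' parts. Let $\beta^n$ be outer
$\delta_n$-actions with $\delta_n\to0$. It suffices to find actions whose
distance to $\beta^n$ on $S$ tends to $0$ along $\omega$. Choosing a word
for each $g\in G$, we get $\beta^n_g$ with
$\|\beta^n_g\beta^n_h-\beta^n_{gh}\|\to0$. By Theorem \ref{thm:known}(4),
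$$\beta^n_g\beta^n_h=\Ad u^n(g,h)\circ\beta^n_{gh},\qquad
\|u^n(g,h)-1\|\to0 .$$
In case (1) we multiply by scalars so that, for each $g,h$, we have
$\tau(\log u^n(g,h))=0$ for large $n$. Define the 3-cocycle $\chi^n$ with
values in $\bT$ by
$$u^n(g,h)u^n(gh,k)=\chi^n(g,h,k)\,\beta^n_g(u^n(h,k))u^n(g,hk).$$
Then $\chi^n\to1$ pointwise. In case (1), applying $\tau\circ\log$ shows
that each value $\chi^n(g,h,k)$ is exactly $1$ for large $n$. (This is the
determinant argument of \cite{EG}.)

Let $C_*$ be the bar complex of $G$, and $B_2\subset C_2$ the group of
boundaries. For large $n$, the character $\chi^n$ of $C_3$ is trivial on
all cycles. In case (1) this holds since $H_3(G,\bZ)$ is finitely
generated, and in case (2) since it is finite. So $\chi^n$ comes from a
character $\bar\chi^n$ of $B_2$. Let $L\subset C_2$ be a finitely generated
subgroup. On $L\cap B_2$, the characters $\bar\chi^n$ tend to $1$, and in
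case (1) they are trivial for large $n$. By the elementary divisor theorem,
these restrictions extend to characters of $L$ with the same property.
Together with $\bar\chi^n$ they define characters of $L+B_2$, which extend
to $C_2$ since $\bT$ is divisible.

Let $L$ increase slowly with $n$. We obtain scalar 2-cochains with
coboundary $\chi^n$ which tend to $1$ pointwise, and in case (1) each of
their values is $1$ for large $n$. After correcting $u^n$ by them,
$(\beta^n,u^n)$ is a cocycle action for large $n$, and $u^n$ keeps the
properties stated above.

Write $(\beta^n,u^n)=(\Ad v^n\circ\alpha^n,\partial v^n)$ by Theorem
\ref{thm:known}(3). Then $v=(v^n)$ is a cocycle in $\cM$. In case (1),
$\ch_1(v)=0$ by Lemma \ref{lem:ch1}, and $\ch_k(v)=0$ for $k\geq2$ by
assumption. So in both cases Theorem \ref{thm:main} gives a unitary
$w=(w_n)$ with $v_g=w\alpha_g(w^*)$. The actions
$\Ad w_n\circ\alpha^n_g\circ\Ad w_n^*$ are as required.

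Next we prove the ``only if'' part of (1). Let $H_{2k}(G,\bQ)\neq0$ for
some $k\geq2$, and let $\alpha$ be an outer action on $M$. By Theorem
\ref{thm:main}(2), there is a cocycle $v$ in $\prod_\omega M$ with
$\ch_1(v)=0$ and $\ch_k(v)\neq0$. For $\omega$-almost all $n$, the
automorphisms $\Ad v^n_s\circ\alpha_s$ form an outer $\delta_n$-action, with
$\lim_\omega\delta_n=0$. Suppose that $G$ is norm stable on $M$. Then there
are actions $\gamma^n$, equal to $\alpha$ modulo $\Int(M)$, such that
$\lim_\omega\|\gamma^n_g-\Ad v^n_g\circ\alpha_g\|=0$ for all $g$.

By Theorem \ref{thm:known}(4), we can change the representing sequences so
that $\gamma^n_g=\Ad v^n_g\circ\alpha_g$. Then $\partial v^n$ is a scalar
2-cocycle. The group $H_2(G,\bZ)$ is finitely generated. So by Lemma
\ref{lem:ch1}, the class of $\partial v^n$ in
$H^2(G,\bT)=\Hom(H_2(G,\bZ),\bT)$ is trivial for $\omega$-almost all $n$.
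Choose $\nu^n_g\in\bT$ such that $\nu^n_gv^n_g$ is an $\alpha$-cocycle.
Then $\nu_g:=\lim_\omega\nu^n_g$ is a character of $G$, and the
$\alpha$-cocycles $\bar\nu_g\nu^n_gv^n_g$ represent $v$. This contradicts
(\ref{eq:flat}).

Finally we prove the ``only if'' part of (2). If $H_3(G,\bQ)\neq0$, there
is a real 3-cocycle $\eta$ which takes the value $1$ on some integral
cycle. Then $e^{i\eta/n}$ is nontrivial in $H^3(G,\bT)$ for every
$n\geq1$. Every class in $H^3(G,\bT)$ is the obstruction of an injective
homomorphism $G\to\Out(R)$ \cite{J-inv}, and $M\cong M\bar\otimes R$. So we
can choose $\beta^n_g\in\Aut(M)$, outer for $g\neq e$, and unitaries
$u^n(g,h)$ with $\beta^n_g\beta^n_h=\Ad u^n(g,h)\circ\beta^n_{gh}$, whose
3-cocycle is $e^{i\eta/n}$. Since $e^{i\eta/n}\to1$, they define a cocycle
action on $\prod_\omega M$.

Let $(v^n_g)$ untwist it, by Lemma \ref{lem:untwist}. For $\omega$-almost
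all $n$, the automorphisms $\Ad v^n_s\circ\beta^n_s$ form an outer
$\delta_n$-action, with $\lim_\omega\delta_n=0$. By Theorem
\ref{thm:known}(4), an action at distance less than $2$ from it on $S$
would lift the homomorphism $G\to\Out(M)$ given by $\beta^n$. This is
impossible, because its obstruction is nontrivial. \hfill$\Box$

\medskip
The assumptions of Theorem \ref{thm:stab} hold for all virtually polycyclic
groups. Since $H_j(\bZ^d,\bQ)\neq0$ exactly for $0\leq j\leq d$, we obtain
the following.

\begin{cor}
Let $M$ be a McDuff factor. If $M$ is of type II$_1$, then $\bZ^d$ is norm
stable on $M$ if and only if $d\leq3$. If $M$ is infinite, then $\bZ^d$ is
norm stable on $M$ if and only if $d\leq2$.
\end{cor}

\end{document}
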